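# Arbitrary spectrahedra: Optimal invariance principles and pseudorandom generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** A spectrahedron of size $k$ is a set $\{x\in\mathbb R^n: x_1A_1+\dots+x_nA_n\preceq B\}$ defined by $k\times k$ symmetric matrices. Arunachalam and Yao (STOC 2022) studied pseudorandom generators (PRGs) for these sets under assumptions of positivity, regularity and bounded width, and asked whether arbitrary spectrahedra can be fooled. We answer this question in Gaussian space. Every distribution that matches $k^{1/3}\,\mathrm{poly}(\log k,1/\delta)$ Gaussian moments $\delta$-fools every spectrahedron of size $k$. For positive spectrahedra, $k^{1/4}\,\mathrm{poly}(\log k,1/\delta)$ moments suffice. Both exponents are optimal. We obtain an explicit PRG for all spectrahedra whose seed length is sublinear in $k$ and logarithmic in $n$. On the Boolean cube the same bounds hold under a regularity condition alone.

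The proof has two main parts. The first is a structure theorem for the boundary of a spectrahedron, obtained from a weighted energy identity and a sharpened heat kernel estimate. The second shows that the resolvent of the defining pencil has low Hermite degree away from this boundary.

## 1 Introduction

A basic goal in derandomization is to fool natural geometric classes of tests. Bounded independence fools halfspaces [DGJ+]. Generators are also known for two extensions of halfspaces, namely polynomial threshold functions (PTFs) [MZ, KM22] and polytopes [HKM, OST]. Polytopes are the feasible regions of linear programs. This paper concerns the feasible regions of semidefinite programs,
$$K=\Big\{x\in\mathbb R^n:\ \sum_i x_iA_i\preceq B\Big\},$$
where $A_1,\dots,A_n,B$ are real symmetric $k\times k$ matrices. We call $K$ a *spectrahedron of size $k$*. It is *positive* if the $A_i$ are all positive semidefinite or all negative semidefinite.

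### 1.1 Prior work and conceptual challenges

#### 1.1.1 Prior work

Arunachalam and Yao [AY] introduced the problem of fooling spectrahedra. They considered positive spectrahedra with $I\preceq\sum_iA_i^2\preceq MI$ and with every $A_i$ small. Their first two open questions ask to remove regularity and to remove positivity. Arunachalam, Regev and Yao [ARY] then found spectrahedra with Gaussian surface area $\Omega(k^{1/6})$. So the logarithmic surface area bound used for polytopes does not extend.

A spectrahedron is an intersection of $k$ PTFs of degree at most $k$, and it is a convex set depending on at most $k^2$ linear forms. General results for these classes [YZ, KSV] give bounds polynomial in $k$ in Gaussian space. For a single PTF of degree $d$, Diakonikolas and Kane [DK] recently proved that $\widetilde O(d^2/\delta^2)$ matching moments suffice, which is nearly optimal. We know of no earlier bound sublinear in $k$ for arbitrary spectrahedra.

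#### 1.1.2 Conceptual challenges

The natural approach is to approximate the largest eigenvalue to accuracy $\theta$ by a Chebyshev polynomial of degree $d\approx\theta^{-1/2}$, and to fool the resulting PTF. This loses in two places.

1. **Rare outliers.** Fooling the PTF costs $d^2\approx1/\theta$ moments. An eigenvalue above the threshold makes the Chebyshev polynomial exponentially large, and suppressing such events is expensive. A general pencil can have them at all scales at once.
2. **Anti-concentration.** The largest eigenvalue must rarely fall within $\theta$ of the threshold. The fluctuation of $|x|$ in dimension $k^2$ guarantees this only for $\theta\approx1/k$.

This route therefore stops at about $k$ moments. We reduce the first cost to $\theta^{-1/2}$ and show that one can take $\theta\approx k^{-2/3}$.

### 1.2 Our main result

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$. A distribution $\mu$ *matches $D$ Gaussian moments* if every polynomial of degree at most $D$ has the same mean under $\mu$ and $\gamma$. Any $D$-wise independent family of standard Gaussians has this property. Throughout, $k\ge3$ and $0<\delta<1/2$.

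**Result 1 (Invariance principle).** *There is an absolute constant $C$ such that, if $\mu$ matches $k^{1/3}(\log k/\delta)^C$ Gaussian moments, then*
$$|\mu(K)-\gamma(K)|\le\delta$$
*for every spectrahedron $K$ of size $k$. For positive spectrahedra, $k^{1/4}(\log k/\delta)^C$ moments suffice.*

Here and below, $\log k/\delta$ means $(\log k)/\delta$.

**Result 2 (Optimality).** *Fix a small $\varepsilon>0$ and let $k\to\infty$. There are a spectrahedron $K$ of size $k$ and a distribution $\mu$ matching $k^{1/3-\varepsilon}$ Gaussian moments with $\gamma(K)\to1$ and $\mu(K)\to0$. The same holds for positive spectrahedra with $k^{1/4-\varepsilon}$ moments.*

The positive example is regular and has constant width. It shows that the anti-concentration theorem and the invariance principle of [AY] cannot hold as stated (Remark 24). We use no result of [AY].

### 1.3 Sketch of the Diakonikolas–Kane argument

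The proof in [DK] first finds a set of large measure on a Euclidean neighbourhood of which the PTF is locally constant. It then replaces indicators of pieces of this set by low-degree polynomials. Finally it certifies the sign of the PTF using second moments of polynomials, which are the same under $\mu$ and $\gamma$. Our proof has the same outline. The neighbourhoods and the certificates come from the linear pencil, and both require different arguments.

### 1.4 First contribution: Geometric properties of spectrahedra

Write $A(x)=\sum_ix_iA_i$, $\lambda(x)=\lambda_{\max}(A(x)-B)$ and $K_z=\{\lambda\le z\}$. Scale the matrices so that $\|B\|_{\rm op}\le1$ and $\|A(h)\|_{\rm op}\le|h|$. Moving a point of $K_0$ by distance $\theta$ keeps it in $K_\theta$. We show that, apart from a set of very small measure, most points can be moved by about $\theta^{1/4}$.

**Result 3 (Collar theorem).** *For $\Lambda\ge\log(k/(\theta\delta))$ and small $\delta$, there is a set $V$ with $\gamma(K_0\setminus V)\le\delta$ whose neighbourhood of radius $\theta^{1/4}(\delta/\Lambda)^{O(1)}$ lies in $K_\theta$ up to measure $e^{-\Lambda}$.*

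The exponent comes from a cancellation. Smoothing a field of eigenvectors by Gaussian noise of rate $t$ changes its mean Rayleigh quotient by $O(t^2)$, although the noise shrinks the matrix by a factor $1-\Theta(t)$. This permits $t\approx\sqrt\theta$, which corresponds to distance $\theta^{1/4}$. To deal with outliers, we insert a weight that moves every evaluation point to its nearest point in $K_0$.

### 1.5 Second contribution: Low-degree resolvents

On a collar, the resolvent $(B+\zeta I-A(x))^{-1}$ is very well approximated by a polynomial of degree about $\theta^{-1/2}$. The resolvent satisfies a linear equation, so second moments certify the approximation under $\mu$ too. This gives an invariance principle with a margin.

**Result 4.** *If $\mu$ matches $\theta^{-1/2}\,\mathrm{poly}(\log(k/\theta),1/\delta)$ Gaussian moments, then*
$$\gamma(K_{-\theta})-\delta\le\mu(K_0)\le\gamma(K_\theta)+\delta.$$

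The same approximation yields anti-concentration at the Tracy–Widom scale $\theta\approx k^{-2/3}$ for every spectrahedron. Positivity improves this to $\theta\approx k^{-1/2}$. Result 1 follows.

### 1.6 Applications

#### 1.6.1 Pseudorandom generators

**Result 5.** *There is an explicit PRG with seed length $k^{1/3}(\log k/\delta)^{O(1)}\log(2n)$ that $\delta$-fools all spectrahedra of size $k$ with respect to $\gamma$. For positive spectrahedra, $k^{1/3}$ can be replaced by $k^{1/4}$. The same seed lengths suffice on $\{-1,1\}^n$ for spectrahedra with small leverage scores (Theorem 21).*

Enumerating the seeds gives a deterministic additive approximation of $\gamma(K)$.

#### 1.6.2 Learning theory

By the duality between moment matching and sandwiching [Baz, KM13], Result 1 gives sandwiching polynomials of the same degree. Polynomial regression [KKMS] then learns spectrahedra agnostically under $\gamma$, to any constant error, in time $n^{\widetilde O(k^{1/3})}$.

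### 1.7 Future work

1. *Can regularity be removed on the cube?* Our assumption-free results are Gaussian.
2. *Can other generators do better?* Result 2 limits only moment matching and bounded independence.
3. *What is the right dependence on $\delta$?* Our exponent is a large constant.

**Organization.** Section 2 collects standard facts. Section 3 proves the collar theorem, and Section 4 approximates resolvents. Section 5 proves anti-concentration. Section 6 proves the invariance principle and constructs the generators. Section 7 proves Result 2.

## 2 Preliminaries

The letters $c,C$ denote positive absolute constants. We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean or Frobenius norm and inner product. Expectations are under $\gamma$ unless indicated, and $\|f\|=(\mathbb E|f|^2)^{1/2}$. The same norm under $\mu$ is $\|f\|_\mu$. The projection of $f$ onto Hermite degrees at most $D$ is $f^{\le D}$. We put $V^r=\{x:\operatorname{dist}(x,V)\le r\}$, and $\Phi$ is the standard normal distribution function. A scalar in a matrix expression stands for that multiple of $I$.

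### 2.1 Gaussian analysis

The Ornstein–Uhlenbeck semigroup is
$$T_tf(x)=\mathbb E_{\xi\sim\gamma}f(e^{-t}x+\sigma_t\xi),\qquad \sigma_t^2=1-e^{-2t}.$$
It is self-adjoint and multiplies Hermite degree $d$ by $e^{-td}$. A *$t$-noisy pair* is $(x,y)$ with $x\sim\gamma$ and $y=e^{-t}x+\sigma_t\xi$. Such a pair is exchangeable.

**Fact 1.**

- (a) $|\nabla T_tf|\le T_t|\nabla f|$. If $0\le f\le1$, then $T_tf$ is $t^{-1/2}$-Lipschitz.
- (b) [Led] For a $t$-noisy pair and Lipschitz $f$, $\ \mathbb E|f(x)-f(y)|\le2\sqrt t\,\mathbb E|\nabla f|$.
- (c) (Davies–Gaffney [Dav92]) If $\operatorname{dist}(U,V)\ge r$, then $\|1_UT_t1_V\|\le e^{-r^2/4t}$.
- (d) If $\deg P\le D$ and $|w|=1$, then $\|\partial_wP\|\le\sqrt D\|P\|$ and $\|\langle w,x\rangle P\|\le2\sqrt{D+1}\|P\|$.

**Fact 2 (Isoperimetry [Bor]).** If $\gamma(V)\ge\Phi(a)$, then $\gamma(V^r)\ge\Phi(a+r)$.

Ehrhard's inequality [Ehr] says that $\Phi^{-1}\circ\gamma$ is concave under Minkowski averages of convex sets. The following use of it is in the spirit of Paouris and Valettas [PV].

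**Lemma 3.** *Let $\Omega$ be convex with $\gamma(\Omega)\ge\Phi(R)$, where $R>0$, and let $h:\Omega\to(0,\infty)$ be concave. There is $m>0$ such that, for all $0<\varepsilon<1$,*
$$\gamma\{x\in\Omega:|h(x)/m-1|\le\varepsilon\}\ge1-2\Phi(-\varepsilon R).$$

*Proof.* The function $\omega(u)=\Phi^{-1}(\gamma\{x\in\Omega:h(x)\ge u\})$ is concave, and $\omega(0)\ge R$. Let $m$ be the largest $u$ with $\omega(u)\ge0$. Concavity gives $\omega((1-\varepsilon)m)\ge\varepsilon R$. It also gives $\omega((1+\varepsilon)m')\le-\varepsilon R$ for every $m'>m$. ∎

**Fact 4 (Kolmogorov [Kol]).** Let $F$ be a smooth function from $\mathbb R$ to a Banach space, and let $M_j=\sup\|F^{(j)}\|$ be finite. Then $M_1\le\frac\pi2M_0^{1-1/m}M_m^{1/m}$ for $m\ge2$. The vector-valued case follows from the scalar case by applying linear functionals.

### 2.2 Matrix analysis and random matrices

**Fact 5 [Dav57].** For $p\ge1$, the function $X\mapsto(\operatorname{Tr}X^{-p})^{-1/p}$ is concave on positive definite matrices.

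**Fact 6 [Tro].** If $\sum_iA_i^2\preceq\sigma^2$, then $\gamma\{\|A(x)\|_{\rm op}\ge u\}\le2ke^{-u^2/2\sigma^2}$.

A *GOE matrix* is a centred Gaussian symmetric $k\times k$ matrix $W$ with $\operatorname{Var}\operatorname{Tr}(MW)=2\operatorname{Tr}(M^2)/k$ for symmetric $M$. Let $F_{\rm sc}$ be the distribution function of the semicircle law on $[-2,2]$.

**Fact 7 (Rigidity [EYY]).** Fix $\varepsilon>0$. With probability $1-o(1)$, the extreme eigenvalues of $W$ are within $k^{-2/3+\varepsilon}$ of $\pm2$, and
$$\sup_E\big|\#\{i:\lambda_i(W)\le E\}-kF_{\rm sc}(E)\big|\le k^\varepsilon .$$

### 2.3 Spectrahedra

A *pencil* is a map $L(x)=B-A(x)$. We set $\lambda(x)=\lambda_{\max}(-L(x))$ and $K_z=\{\lambda\le z\}=\{L+z\succeq0\}$. The pencil is *normalized* if $\|B\|_{\rm op}\le1$ and $\|A(h)\|_{\rm op}\le|h|$ for all $h$. In that case $\lambda$ is convex and $1$-Lipschitz, and $(L+z)/(1+|z|)$ is normalized too.

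**Lemma 8 (Normal form).** *Let $K$ be a spectrahedron of size $k$ with $\gamma(K)\ge\delta$, and put $\kappa=\delta^2/2$. Then $K=K_0$ for a normalized pencil of size $k$ such that $L(x_0)=\kappa I$ at some point with $|x_0|\le\delta^{-1/2}$. Positivity is preserved.*

*Proof.* Let $x_0$ be the mean of $\gamma$ conditioned on $K$. Cauchy–Schwarz gives $|x_0|\le\delta^{-1/2}$.

Suppose $K\subseteq\{\langle w,x\rangle\le b\}$ with $|w|=1$. Under the conditioned measure, $b-\langle w,x\rangle$ is nonnegative and has density at most $1/(\delta\sqrt{2\pi})$. Its mean is therefore at least $\delta$. Hence $K$ contains the ball of radius $\delta$ about $x_0$, which means $\pm\delta A(h)\preceq L(x_0)$ for $|h|\le1$.

It follows that the whole pencil annihilates $\ker L(x_0)$. Restrict to the complement of this kernel, conjugate by $L(x_0)^{-1/2}$, and pad with an identity block to size $k$. Now $L(x_0)=I$, $\|A(h)\|_{\rm op}\le|h|/\delta$ and $\|B\|_{\rm op}\le1+\delta^{-3/2}$. Multiply by $\kappa$. ∎

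### 2.4 Pseudorandomness

We need less than exact moment matching.

**Definition 9.** A distribution $\mu$ is *$(D,\delta)$-dominated* for a pencil if $\|P\|_\mu^2\le(1+\delta)\|P\|^2$ for every polynomial $P$ of degree at most $D$ in the entries of $A(x)$.

Matching $2D$ Gaussian moments implies domination for every pencil. Shifting or rescaling the pencil, and the changes made in Lemma 8, preserve domination.

## 3 Geometric properties of spectrahedra

In this section $L$ is normalized. For $0<t\le1$ we will use
$$L(x\cosh t)=\cosh t\cdot L(x)-(\cosh t-1)B\succeq\cosh t\cdot L(x)-t^2. \tag{1}$$

### 3.1 A weighted energy identity

The next identity is an analogue, for the noise operator, of the weighted identities of Agmon [Agm].

**Lemma 10.** *Let $Y:\mathbb R^n\to\mathbb R^{k\times k}$ be bounded and measurable, let $\psi=T_tY$, and let $w:\mathbb R^n\to\mathbb R$ be Lipschitz. Then*
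$$\mathbb E\big[e^w\langle\psi,T_t(LY)\rangle\big]=\mathbb E\big[e^w\langle\psi,\,L(x\cosh t-\sinh t\,\nabla w)\,\psi\rangle\big].$$

*Proof.* Differentiating the Gaussian kernel gives $T_t(x_iY)=e^{-t}x_i\psi+2\sinh t\,\partial_i\psi$. Put $u_i=\langle\psi,A_i\psi\rangle$. Since $A_i$ is symmetric,
$$\langle\psi,T_t(LY)\rangle=\langle\psi,B\psi\rangle-e^{-t}\langle x,u\rangle-\sinh t\,\operatorname{div}u .$$
Integration by parts gives $\mathbb E[e^w\operatorname{div}u]=\mathbb E[e^w\langle x-\nabla w,u\rangle]$. Finally, $e^{-t}+\sinh t=\cosh t$. ∎

### 3.2 A sharpened Davies estimate

Davies' estimate gives $\|e^{\beta\varphi}T_te^{-\beta\varphi}\|\le e^{\beta^2t}$ for $1$-Lipschitz $\varphi$. We need a version that gains a factor $e^{-\beta^2s}$ when the inner weight is first smoothed for time $s$. The proof uses entropic interpolation, as developed by Léonard [Léo].

**Lemma 11.** *Let $\varphi$ be $1$-Lipschitz, $\beta>0$, $0<s\le t/4$, and $f=1/T_se^{\beta\varphi}$. Then*
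$$\mathbb E\big[e^{2\beta\varphi}(T_tf)^2\big]\le\exp\big(2\beta^2(t-s)+4\beta^2s^2/t\big).$$

*Proof.* Call the left side $\mathcal I$, and put $g=e^{2\beta\varphi}T_tf/\mathcal I$. For $0\le\tau\le t$ let
$$f_\tau=T_\tau f,\qquad g_\tau=T_{t-\tau}g,\qquad m_\tau=f_\tau g_\tau .$$
Each $m_\tau$ is a probability density with respect to $\gamma$. All these functions have Lipschitz logarithms, which justifies the differentiations below. Define $a,b\ge0$ by
$$a(\tau)^2=\mathbb E[m_\tau|\nabla\log g_\tau|^2],\qquad b(\tau)^2=\mathbb E[m_\tau|\nabla\log f_\tau|^2].$$
Fact 1(a) and Cauchy–Schwarz give $|\nabla T_\tau h|^2/T_\tau h\le T_\tau(|\nabla h|^2/h)$ for positive $h$. By self-adjointness, $a$ is nondecreasing and $b$ is nonincreasing.

Integration by parts gives
$$\frac{d}{d\tau}\mathbb E[m_\tau\varphi]=\mathbb E[m_\tau\langle\nabla\varphi,\nabla\log g_\tau-\nabla\log f_\tau\rangle]\le a+b,$$
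$$\frac{d}{d\tau}\mathbb E[m_\tau\log g_\tau]=a^2,\qquad \frac{d}{d\tau}\mathbb E[m_\tau\log f_\tau]=-b^2 .$$
Let $J(\tau)=\mathbb E[m_\tau(2\beta\varphi-\log g_\tau+\log f_\tau)]$. Then $J(t)=\log\mathcal I$, and
$$J'\le2\beta^2-(a-\beta)^2-(b-\beta)^2. \tag{2}$$

We next bound $J(s)$. Apply Jensen's inequality to the kernel of $T_s$ tilted by $g_s/g_0(x)$. This gives
$$\frac{T_s[g_s(\beta\varphi-\log g_s)]}{g_0}+\log g_0\le\log T_se^{\beta\varphi}=-\log f .$$
Write $H_\tau=\mathbb E[m_\tau\log m_\tau]\ge0$. Multiplying by $m_0$ and integrating yields $\mathbb E[m_s(\beta\varphi-\log g_s)]\le-H_0$. Hence
$$J(s)\le H_s-2H_0\le\int_0^s(a^2-b^2)\,d\tau\le s\big(a(s)^2-b(s)^2\big).$$

Put $u=(a(s)-\beta)_+$ and $v=(\beta-b(s))_+$. Then $a(s)^2-b(s)^2\le2\beta(u+v)+u^2$. By monotonicity and (2), $J'\le2\beta^2-u^2-v^2$ on $[s,t]$. Therefore
$$J(t)\le2\beta^2(t-s)+2\beta s(u+v)-(t-2s)(u^2+v^2)\le2\beta^2(t-s)+\frac{2\beta^2s^2}{t-2s}.$$
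Since $t-2s\ge t/2$, the lemma follows. ∎

### 3.3 Points outside a spectrahedron are unstable under noise

We combine the two lemmas. Starting from almost any point outside $K_\theta$, noise of rate $s$ has a constant probability of ending at distance $\Omega(\sqrt s)$ from $K_0$.

**Proposition 12.** *Let $K_0\ne\emptyset$, $\varphi=\operatorname{dist}(\cdot,K_0)$, $0<\theta<1$, $R\ge2$ and $0<s\le\sqrt\theta/R^4$. The set*
$$U_s=\big\{x:\ T_s1_{\{\varphi\le\sqrt s/10\}}(x)\ge0.9\big\}$$
*satisfies $\gamma(U_s\setminus K_\theta)\le C\sqrt{k/\theta}\,e^{-R}$.*

*Proof.* Put $\beta=R/\sqrt s$ and $t=R^2s$. Then
$$s\le t/4,\qquad t^2\le\theta/2,\qquad\beta^2s^2=t,\qquad\beta^2t^3\le1 .$$
Let $f=1/T_se^{\beta\varphi}$, so $0<f\le1$.

*Step 1: $f$ is large on $U_s$.* Fix $x\in U_s$. Since $\Phi(1.2)<0.9$, Fact 2 shows that $\varphi(e^{-s}x+\sigma_s\xi)$ is stochastically at most $\sqrt s/10+\sigma_s(Z-1.2)_+$, where $Z$ is standard normal. As $s\le\sigma_s^2\le2s$,
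$$1/f(x)\le e^{R/10}\big(1+e^{R^2-1.2R}\big)\le2e^{R^2-R}. \tag{3}$$

*Step 2: a field of negative energy.* Let $\Pi(x)$ be the projection onto the top eigenspace of $-L(x)$, divided by its rank. Put $Y=f\,1_{\{\lambda>\theta\}}\Pi$ and $\psi=T_tY$. Then $\psi\succeq0$ and $|\psi|\le\operatorname{Tr}\psi\le T_tf$. Also $LY=-\lambda Y\preceq-\theta Y$, so
$$\langle\psi,T_t(LY)\rangle\le-\theta|\psi|^2. \tag{4}$$

*Step 3: the weight.* Let $h=\tanh t$ and $d=2(\beta-1)h$. Define a Lipschitz function $w\ge0$ by
$$w=\frac{\varphi^2}{2h}\quad\text{if }\varphi\le d,\qquad w=\frac{d\varphi-d^2/2}{h}\quad\text{if }\varphi\ge d .$$
The point $x-h\nabla w$ is obtained by moving $x$ a distance $\min(\varphi,d)$ towards its nearest point in $K_0$. It is therefore at distance $(\varphi-d)_+$ from $K_0$. By (1),
$$L(x\cosh t-\sinh t\,\nabla w)\succeq-2(\varphi-d)_+-\theta/2 .$$
Lemma 10 and (4) now give
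$$\frac\theta2\|\psi\|^2\le\frac\theta2\mathbb E[e^w|\psi|^2]\le2\,\mathbb E\big[e^w(\varphi-d)_+(T_tf)^2\big].$$

Where $\varphi\ge d$, the bound $h\ge t-t^3/3$ gives
$$e^w(\varphi-d)\le e^{w+2(\varphi-d)}=e^{2\beta\varphi-2h(\beta^2-1)}\le Ce^{2\beta\varphi-2\beta^2t}.$$
By Lemma 11, $\theta\|\psi\|^2\le Ce^{-2\beta^2s}=Ce^{-2R^2}$. Thus
$$\mathbb E[f1_{\{\lambda>\theta\}}]=\mathbb E\operatorname{Tr}\psi\le\sqrt k\,\|\psi\|\le C\sqrt{k/\theta}\,e^{-R^2}.$$
Comparing with (3) finishes the proof. ∎

### 3.4 The collar theorem

**Theorem 13.** *Let $0<\theta<1/2$, let $\delta$ be below a small absolute constant, and let $\Lambda\ge\log(k/(\theta\delta))$. There are a set $V$ and a radius $r\ge\theta^{1/4}(\delta/\Lambda)^C$ such that*
$$\gamma(K_0\setminus V)\le\delta,\qquad\gamma(V^r\setminus K_\theta)\le e^{-\Lambda}.$$

*Proof.* We may assume $K_0\ne\emptyset$. Put $\eta=\delta/800$ and $\theta'=\theta/\lceil1/\eta\rceil$. Some $z\in[0,\theta-\theta']$ satisfies $\gamma(K_{z+\theta'}\setminus K_z)\le\eta$. Let $\varphi=\operatorname{dist}(\cdot,K_z)$.

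Apply Proposition 12 to $(L+z)/2$, with margin $\theta'/2$ and $R=4\Lambda$. For every $s\le s_0:=\sqrt{\theta'/2}/R^4$ we get
$$\gamma(U_s\setminus K_{z+\theta'})\le e^{-2\Lambda}\le\eta. \tag{5}$$

For $0<\rho\le\rho_0:=\sqrt{s_0}/20$, put $s=(20\rho)^2$ and
$$V_\rho=\{T_s1_{\{\varphi\le2\rho\}}\ge0.95\}.$$
Fact 1(a) gives $(V_\rho)^\rho\subseteq U_s$. So, by (5), every $V_\rho$ satisfies the second conclusion with $r=\rho$. It remains to choose $\rho$.

Let $M(\rho)=\gamma\{0<\varphi\le\rho\}$ and $\Delta(\rho)=M(2\rho)-M(\rho)$. Apply Fact 1(b) to the function of $\varphi$ that falls linearly from $1$ at $\rho$ to $0$ at $2\rho$. For an $s$-noisy pair this gives
$$\Pr[\varphi(x)\le\rho,\ \varphi(y)>2\rho]\le40\Delta(\rho).$$
By Markov's inequality,
$$\gamma(\{\varphi\le\rho\}\setminus V_\rho)\le800\Delta(\rho). \tag{6}$$
Also $\gamma(V_\rho\setminus K_z)\le2\eta$ by (5). Hence $M(\rho)\le800\Delta(\rho)+2\eta$.

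Whenever $\Delta(\rho)>\eta$, we therefore have both $M(2\rho)>\eta$ and $M(\rho)\le\frac{802}{803}M(2\rho)$. Since $M\le1$, this can happen for at most $C\log(1/\eta)$ consecutive values $\rho=2^{-j}\rho_0$, $j=0,1,\dots$. So some $\rho\ge\eta^C\rho_0$ has $\Delta(\rho)\le\eta$. For this $\rho$, (6) gives $\gamma(K_0\setminus V_\rho)\le\delta$. ∎

## 4 Low-degree approximation of resolvents

Let $L$ be normalized. The pencil depends only on the projection of $x$ onto $(\ker A)^\perp$. We may therefore assume that $A$ is injective and $n\le k^2$. Definition 9 then applies to all polynomials in $x$.

### 4.1 Parameters

Fix $0<\theta<1/2$, and let $\delta$ be below a small absolute constant. For a large absolute constant $C_1$, put
$$\ell=\log\frac{k}{\theta\delta},\qquad\Lambda=\frac{\ell^4}{\delta^2},\qquad r=\theta^{1/4}\Big(\frac\delta\ell\Big)^{C_1},$$
$$t=\frac{r^2}{16\Lambda},\qquad D=\Big\lceil\frac{\ell^3}t\Big\rceil,\qquad p=\lceil2\ell\rceil. \tag{7}$$
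Thus $\ell$ is large and $D=\theta^{-1/2}(\ell/\delta)^{O(1)}$.

Call a quantity *moderate* if it is at most $e^{O(\ell)}$, and *negligible* if it is at most $e^{-\Omega(\ell^2)}$. For example, $k$, $1/\theta$, $1/\delta$, $D$ and $4^p$ are moderate. A moderate multiple of a negligible quantity is negligible.

**Lemma 14.** *Let $z\ge0$ and $\eta\ge\theta(1+z)/20$. There is a set $V$ such that, for a $t$-noisy pair,*
$$\Pr[x\in K_z,\ y\notin V]\le\delta/\ell^2,\qquad\gamma(V^{2r}\setminus K_{z+\eta})\le e^{-\Lambda}.$$

*Proof.* Apply Theorem 13 to $(L+z)/(1+z)$ with margin $\theta/20$ and error $\delta/(2\ell^2)$. If $C_1$ is large, the resulting set $V_0$ has collar radius at least $3r$. Take $V=V_0^r$. Fact 1(c) gives $\Pr[x\in V_0,\ y\notin V]\le e^{-4\Lambda}$. ∎

Fact 1(c) also shows that, if $\gamma(V^r\setminus\Omega)\le e^{-\Lambda}$, then
$$\|1_{\Omega^c}T_\tau1_V\|\le2e^{-\Lambda/2}\qquad(0<\tau\le4t). \tag{8}$$

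### 4.2 Main approximation theorem

The following is an estimate of Combes–Thomas type [CT], with Hermite degree in the role of distance.

**Theorem 15.** *Let $\zeta$ be moderate and $\theta(1+\zeta)/20\le\eta\le\zeta$. Put $\Omega=K_{\zeta-\eta}$. Let $G=\eta(L+\zeta)^{-1}$ on $\Omega$ and $G=0$ elsewhere. Suppose $\gamma(V^r\setminus\Omega)\le e^{-\Lambda}$, and let $f=T_tf_0$ with $|f_0|\le2\cdot1_V$. Define $F_j=fG^j$, where $G^0=I$, and $P_j=F_j^{\le D}$. Then the quantities*
$$\|F_j-P_j\|\quad(0\le j\le p),\qquad\|(L+\zeta)P_{j+1}-\eta P_j\|\quad(0\le j<p)$$
*are negligible.*

*Proof.* Replace $L$ by $(L+\zeta)/(1+\zeta)$ and $\eta$ by $\eta/(1+\zeta)$. Now $L$ is normalized, $\theta/20\le\eta\le1$, $L\succeq\eta$ on $\Omega$, and $LG=\eta1_\Omega$. Also $\|G\|_{\rm op}\le1$ and $t^2\le\eta/2$.

*Step 1: a high-pass filter.* Let $m=\lceil\ell^2\rceil$ and $S=(\mathrm{Id}-T_{t/m})^m$. On degree $d$, the operator $S$ multiplies by $(1-e^{-td/m})^m$. This is at least $1/2$ for $d>D$, so $\|F_j-P_j\|\le2\|SF_j\|$. The operator $T_tS$ has norm at most $\sup_de^{-td}(td/m)^m\le e^{-m}$.

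Fix $j\le p$ and put $Y_i=G^i\cdot(S^2F_j)$. Then $\|T_tY_0\|$ is negligible. By self-adjointness,
$$\|SF_j\|^2=\mathbb E[f\operatorname{Tr}Y_j]=\mathbb E[f_0\operatorname{Tr}T_tY_j]\le2\sqrt k\,\|T_tY_j\|. \tag{9}$$

*Step 2: localization.* Pointwise,
$$|Y_i|\le b:=2\sqrt k\,(\mathrm{Id}+T_{t/m})^{2m}T_t1_V .$$
Both $b$ and $T_tb$ are combinations of functions $T_\tau1_V$ with $\tau\le4t$, with coefficients summing to $2\sqrt k\,4^m$. By (8) and Cauchy–Schwarz,
$$\mathbb E[(1+|x|)1_{\Omega^c}(T_\tau1_V)^2]\le4ke^{-\Lambda/2}.$$
Since $\Lambda\ge\ell^4$, there is a negligible $\varepsilon$ such that, for all $i$,
$$\|1_{\Omega^c}Y_i\|\le\varepsilon,\qquad\mathbb E[(1+|x|)1_{\Omega^c}|T_tY_i|^2]\le\varepsilon^2 .$$

*Step 3: the energy estimate.* Let $\psi=T_tY_{i+1}$. We have $LY_{i+1}=\eta1_\Omega Y_i$. By (1), $L(x\cosh t)\succeq\eta/2$ on $\Omega$, and everywhere $L(x\cosh t)\succeq-1-2|x|$. Lemma 10 with $w=0$ gives
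$$\frac\eta2\|\psi\|^2-2\varepsilon^2\le\eta\,\mathbb E\langle\psi,T_t(1_\Omega Y_i)\rangle\le\eta\|\psi\|\big(\|T_tY_i\|+\varepsilon\big).$$
Hence $\|T_tY_{i+1}\|\le2\|T_tY_i\|+4\varepsilon/\sqrt\eta$. As $2^p$ is moderate, $\|T_tY_j\|$ is negligible. By (9), so is $\|F_j-P_j\|$.

*Step 4: the residual.* We have
$$LP_{j+1}-\eta P_j=-L(F_{j+1}-P_{j+1})+\eta(F_j-P_j)-\eta1_{\Omega^c}F_j .$$
The left side has degree at most $D+1$, so we may project the right side onto these degrees. The last two terms are negligible, the last one by (8). By Fact 1(d) and duality, multiplication by $L$ followed by this projection has moderate norm. So the first term is negligible as well. ∎

## 5 Anti-concentration for spectrahedra

**Theorem 16.** *Let $\delta$ be below a small absolute constant, and let $L$ be in the normal form of Lemma 8. Then $\gamma(K_\theta\setminus K_{-\theta})\le\delta$ for $\theta=k^{-2/3}(\delta/\log k)^{C_2}$, where $C_2$ is an absolute constant. If the pencil is positive, this holds for $\theta=k^{-1/2}(\delta/\log k)^{C_2}$.*

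### 5.1 Arbitrary spectrahedra

Suppose the shell $\Sigma=K_\theta\setminus K_{-\theta}$ has measure greater than $\delta$. We construct a slowly varying approximate top eigenvector. Its Rayleigh quotient has a large gradient, and moving along that gradient contradicts the collar property. We use the conventions of Section 4.

*Step 1: an approximate eigenvector.* Take $V$ from Lemma 14 with $z=\eta=\theta$. Apply Theorem 15 with $\zeta=3\theta$, $\eta=\theta$ and $f=T_t1_V$. Thus $\Omega=K_{2\theta}$, and $G=\theta(L')^{-1}$ on $\Omega$, where $L'=L+3\theta$.

On $\Sigma$ we have $\|4G\|_{\rm op}\ge1$, and $\mathbb E[f1_\Sigma]\ge\delta/2$. So for some standard basis vector $e$, the field $\psi=f(4G)^pe$ satisfies $\|\psi\|^2\ge\delta^2/(4k)$. Moreover $|\psi|\le4^pf$, and $\psi$ is negligibly close in $L^2$ to $P=\psi^{\le D}$.

Splitting the spectrum of $L'$ at $8\theta$ gives $\langle\psi,L'\psi\rangle\le8\theta|\psi|^2+8\theta4^{-p}$. Therefore
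$$\mathbb E\langle\psi,L'\psi\rangle\le9\theta\|\psi\|^2. \tag{10}$$

*Step 2: its gradient is large.* For $v\in\mathbb R^k$ let $\mathsf u(v)=(\langle v,A_iv\rangle)_{i\le n}$, and put $u(x)=\mathsf u(\psi(x))$. The bilinear map associated with $\mathsf u$ has norm at most $1$. Since $A(x-x_0)=\kappa-L(x)$, (10) gives
$$\mathbb E\langle x-x_0,u\rangle\ge(\kappa-9\theta)\|\psi\|^2\ge\frac\kappa2\|\psi\|^2 .$$

Take an $e^{-\ell^2}$-net of the unit sphere in $\mathbb R^k$ with at most $e^{2k\ell^2}$ points. Except with negligible probability, every net point $v$ satisfies $\langle x,\mathsf u(v)\rangle\le3\ell\sqrt k\,|\mathsf u(v)|$. Approximating $\psi/|\psi|$ by a net point shows that $\mathbb E\langle x,u\rangle\le3\ell\sqrt k\,\mathbb E|u|$ up to a negligible error. As $|x_0|\le\delta^{-1/2}$,
$$\mathbb E|u|\ge\frac{c\,\delta^{5/2}}{\ell\sqrt k}\|\psi\|^2. \tag{11}$$

*Step 3: its gradient varies slowly.* Let $x_\alpha=x\cos\alpha+\xi\sin\alpha$, with $x,\xi$ independent standard Gaussian vectors. If $P_d$ is the Hermite component of $P$ of degree $d$, then
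$$\mathbb E\langle P(x_\alpha),P(x_{\alpha'})\rangle=\sum_{d\le D}\|P_d\|^2\cos^d(\alpha-\alpha').$$
The function $\cos^d$ is the characteristic function of a sum of $d$ random signs, whose $2j$-th moment is at most $(jd)^j$. Hence $\|\partial_\alpha^jP(x_\alpha)\|\le(jD)^{j/2}\|P\|$. Leibniz's rule gives
$$\mathbb E|\partial_\alpha^m\mathsf u(P(x_\alpha))|\le2^m(mD)^{m/2}\|P\|^2 .$$

The difference $u-\mathsf u(P)$ is negligible in $L^1$, and $\|P\|^2/\mathbb E|u|$ is moderate by (11). Apply Fact 4 in the space $L^1$ with $m=\lceil\ell\rceil$. This yields
$$\mathbb E|\partial_\alpha\mathsf u(P(x_\alpha))|\le C\sqrt{\ell D}\;\mathbb E|u| .$$
Choose $\alpha=c/\sqrt{\ell D}\le r$ with $c$ small, and put $y=x_\alpha$. Then $\mathbb E|u(x)-u(y)|\le\frac12\mathbb E|u|$. Let $\nu(y)=u(y)/|u(y)|$, with $\nu=0$ where $u=0$. We obtain
$$\mathbb E\langle u(x),\nu(y)\rangle\ge\tfrac12\mathbb E|u|. \tag{12}$$

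*Step 4: the displacement.* Let $x'=x+\sin\alpha\cdot\nu(y)$. Given $y$, this shifts the Gaussian vector $x$ by at most one standard deviation, so the likelihood ratio has second moment at most $e$. By Cauchy–Schwarz, $\Pr[x'\in E]\le\sqrt{e\,\gamma(E)}$ for every set $E$. In particular $\Pr[x'\in V^{2r}\setminus\Omega]$ is negligible.

If $x\in V^r$, then $x'\in V^{2r}$. Outside $V^r$ the field $\psi$ has negligible norm, by Fact 1(c). Hence $\mathbb E[(1+|x|)|\psi(x)|^21_{\{x'\notin\Omega\}}]$ is negligible. Since $L'\succeq0$ on $\Omega$, the quantity
$$\mathbb E\langle\psi(x),L'(x')\psi(x)\rangle=\mathbb E\langle\psi,L'\psi\rangle-\sin\alpha\;\mathbb E\langle u(x),\nu(y)\rangle$$
is nonnegative up to a negligible error. Now (10), (11) and (12) give
$$\theta\ge\frac{c\,\delta^{5/2}}{\ell\sqrt k\,\sqrt{\ell D}}\ge\theta^{1/4}k^{-1/2}(\delta/\ell)^C .$$
Thus $\theta\ge k^{-2/3}(\delta/\ell)^{4C/3}$. Since $\ell=O(C_2\log(k/\delta))$, this is false when $C_2$ is large. ∎

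### 5.2 Positive spectrahedra

Here we keep the original coordinates, and assume by symmetry that all $A_i\succeq0$. If all $A_i$ vanish, the shell is empty. Otherwise we use a change of density in the style of Lewis [Lew].

On the range of $\sum_iA_i$, maximize $\log\det A(v)$ over $v\ge0$ with $|v|\le1$. Let $N=A(v)$ at the maximizer, and put $\widetilde A_i=N^{-1/2}A_iN^{-1/2}$ on this range. Then $\sum_iv_i\widetilde A_i=I$. The first-order conditions give $\operatorname{Tr}\widetilde A_i\le kv_i$, since the Lagrange multiplier equals the rank of $N$. Positivity now gives
$$\sum_i\widetilde A_i^2\preceq\sum_i(\operatorname{Tr}\widetilde A_i)\widetilde A_i\preceq k .$$
By Fact 6, with probability at least $1-\delta/2$,
$$A(x-x_0)\preceq\rho N,\qquad\rho=\sqrt{2k\log(4k/\delta)}+\sqrt{k/\delta}.$$

Suppose this holds and $x\in K_\theta$, that is, $A(x-x_0)\preceq\kappa+\theta$. With $\eta=2\theta/(\kappa+\theta)$ we get
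$$A(x-\eta\rho v-x_0)\preceq(1-\eta)A(x-x_0)\preceq\kappa-\theta .$$
So $x-\eta\rho v\in K_{-\theta}$. A translation of length $\eta\rho$ changes Gaussian measure by at most $\eta\rho$. Hence $\gamma(K_\theta)\le\gamma(K_{-\theta})+\eta\rho+\delta/2$, and $\eta\rho\le\delta/2$ for the stated $\theta$. ∎

## 6 Invariance principle for spectrahedra

### 6.1 Invariance principle with a margin

**Theorem 17.** *Let $L$ be normalized, and let $\mu$ be $(D+1,\delta)$-dominated, with parameters as in (7). Then*
$$\gamma(K_{-\theta})-C\delta\le\mu(K_0)\le\gamma(K_\theta)+C\delta .$$

Both bounds use the following observation.

**Claim 18.** *Let $V,E$ be sets, let $\Xi\in L^2(\gamma)$, and put $Q=\Xi^{\le D}$. If $\|\Xi-T_t1_V\|=O(\delta)$ and $\|1_EQ\|_\mu=O(\delta)$, then $\mu(E)\le1-\gamma(V)+O(\delta)$.*

*Proof.* We have $\sqrt{\mu(E)}\le\|1-Q\|_\mu+\|1_EQ\|_\mu$. By domination, $\|1-Q\|_\mu\le\sqrt{1+\delta}\,\|1-Q\|$. Finally,
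$$\|1-Q\|\le\|1-\Xi\|\le\|T_t1_{V^c}\|+O(\delta)\le\sqrt{1-\gamma(V)}+O(\delta).$$
Squaring gives the claim. ∎

*Proof of Theorem 17.* We use the conventions of Section 4. Put $z_*=2k/\sqrt\delta$. Since $\lambda\le1+|x|$ and $n\le k^2$, the event $\{\lambda>z_*\}$ has probability $O(\delta)$ under both $\gamma$ and $\mu$. By domination, the residuals in Theorem 15 are negligible in $L^2(\mu)$ too.

**Lower bound.** After replacing $L$ by $(L-\theta)/2$ and $\theta$ by $\theta/4$, it suffices to prove $\mu(K_{2\theta})\ge\gamma(K_0)-O(\delta)$. The resulting change in $D$ is absorbed by increasing $C_1$.

Take $V$ from Lemma 14 with $z=0$ and $\eta=\theta$. Then $\gamma(V)\ge\gamma(K_0)-\delta$. Let $f=T_t1_V$ and $Q=f^{\le D}$. For $\zeta\in[2\theta,z_*]$ put
$$P_\zeta=\big(f\,1_{K_\theta}(L+\zeta)^{-1}\big)^{\le D},\qquad R_\zeta=(L+\zeta)P_\zeta-QI .$$
Then $\|P_\zeta\|\le\sqrt k/\theta$. Theorem 15 with $\eta=\zeta-\theta$ and $j=0$ shows that $R_\zeta$ is negligible.

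Suppose $|\lambda(x)-\zeta|\le h$. Evaluating the equation for $R_\zeta$ on a unit top eigenvector of $-L(x)$ gives
$$|Q(x)|\le h|P_\zeta(x)|+|R_\zeta(x)| .$$
Let $E=\{2\theta<\lambda\le z_*\}$. Sum the squares of these bounds over a grid of values $\zeta$ with spacing $h=\delta^2\theta^2/(kz_*)$. The grid has moderate size $O(z_*/h)$, so up to a negligible error,
$$\|1_EQ\|_\mu^2\le C\,\frac{z_*}{h}\cdot\frac{h^2k}{\theta^2}=O(\delta^2).$$
Claim 18 with $\Xi=f$ gives $\mu(E)\le1-\gamma(K_0)+O(\delta)$, as required.

**Upper bound.** We detect an eigenvalue above the threshold by the trace of a high power of a resolvent. We then divide this trace by its local typical value.

Let $a_j=1.1^j\theta$, for the $O(\ell)$ indices $j\ge0$ with $a_j\le z_*$. Take $V_j$ from Lemma 14 with $z=1.1a_j$ and $\eta=0.1a_j$. Define
$$\Omega_j=K_{1.2a_j},\qquad G_j=0.1a_j(L+1.3a_j)^{-1}1_{\Omega_j},\qquad H_j=\operatorname{Tr}(3G_j)^p .$$
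Then $0\le H_j\le k3^p$ everywhere, and $H_j\ge1$ on $\Sigma_j=\{a_j<\lambda\le1.1a_j\}$.

*Step 1: $H_j$ is locally almost constant.* Let $(x,y)$ be a $t$-noisy pair, and put
$$V_j'=\{y\in V_j:\ \Pr[x\notin\Omega_j\mid y]\le e^{-\Lambda/4}\}.$$
By (8) and Markov's inequality, $\gamma(V_j\setminus V_j')$ is negligible.

By Fact 5, $H_j^{-1/p}$ is positive and concave on $\Omega_j$. For $y\in V_j'$, apply Lemma 3 to the conditional Gaussian law of $x$, with $R=c\sqrt\Lambda$ and $\varepsilon=\delta/(4p)$. Here $\varepsilon R\ge c\ell$. We obtain $M_j(y)>0$ such that
$$\Pr\big[\,|H_j(x)/M_j(y)-1|>\delta\ \big|\ y\,\big]\ \text{ is negligible.} \tag{13}$$

*Step 2: the test function.* Let $V$ be the union of the sets $\{y\in V_j':M_j(y)\ge1/2\}$. Partition $V$ into sets $V_j''$, with $V_j''$ contained in the $j$-th of these sets.

By Lemma 14 and (13), $\Pr[x\in\Sigma_j,\ y\notin V]\le2\delta/\ell^2$. Summing over $j$ gives
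$$\gamma(V)\ge1-\gamma(K_\theta)-O(\delta).$$
Put $f_j=T_t(1_{V_j''}/M_j)$ and $\Xi=\sum_jH_jf_j$. Then
$$\Xi(x)-T_t1_V(x)=\mathbb E\Big[\sum_j1_{V_j''}(y)\Big(\frac{H_j(x)}{M_j(y)}-1\Big)\ \Big|\ x\Big].$$
At most one summand is nonzero, and its absolute value is moderate. So (13) gives $\|\Xi-T_t1_V\|\le2\delta$.

*Step 3: the certificate.* Let $P_{j,i}=(f_jG_j^i)^{\le D}$. Then
$$Q=\Xi^{\le D}=3^p\sum_j\operatorname{Tr}P_{j,p}.$$
By Theorem 15, each polynomial $(L+1.3a_j)P_{j,i+1}-0.1a_jP_{j,i}$ with $i<p$ is negligible in $L^2(\mu)$. On $K_0$ we have $L+1.3a_j\succeq1.3a_j$. Hence, up to negligible errors,
$$\|1_{K_0}P_{j,i+1}\|_\mu\le\tfrac1{13}\|1_{K_0}P_{j,i}\|_\mu .$$
Since $\|P_{j,0}\|_\mu\le3\sqrt k$, we get $\|1_{K_0}Q\|_\mu\le Ck\ell(3/13)^p$ up to a negligible error. This is $O(\delta)$. Claim 18 with $E=K_0$ completes the proof. ∎

### 6.2 Removing the margin

**Theorem 19.** *There is an absolute constant $C_3$ with the following property. Let $K$ be a spectrahedron of size $k$. Put $D_*=\lceil k^{1/3}(\log k/\delta)^{C_3}\rceil$, or $D_*=\lceil k^{1/4}(\log k/\delta)^{C_3}\rceil$ if $K$ is positive. If $\mu$ is $(D_*,\delta)$-dominated for the pencil of $K$, then $|\mu(K)-\gamma(K)|\le C\delta$.*

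*Proof.* We may assume that $\delta$ is small and $K\ne\emptyset$. If $\gamma(K)\ge\delta$, put the pencil in normal form and apply Theorem 17 with $\theta$ from Theorem 16. The degree required is $\theta^{-1/2}(\ell/\delta)^{O(1)}\le D_*$.

Suppose $\gamma(K)<\delta$. For $z>0$, the set $\{\lambda=z\}$ lies in the boundary of the convex set $K_z$, so it is null. Thus $z\mapsto\gamma(K_z)$ is continuous on $[0,\infty)$, and some $z$ has $\gamma(K_z)=\delta$. The first case gives $\mu(K)\le\mu(K_z)\le C\delta$. ∎

Rescaling $\delta$ proves Result 1.

### 6.3 Application: Pseudorandom generators

**Theorem 20.** *There is an explicit generator with seed length $O(D_*\log(nk/\delta))$ that $O(\delta)$-fools the corresponding class of spectrahedra with respect to $\gamma$.*

*Proof.* Let $q\ge n$ be a power of two. Generate $2D_*$-wise independent uniform values $b_1,\dots,b_n\in\{0,\dots,q-1\}$ by evaluating a random polynomial over $\mathbb F_q$. This uses $2D_*\log_2q$ bits. Output $\widetilde x_i=\Phi^{-1}((b_i+\frac12)/q)$, rounded to accuracy $1/q$.

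For the analysis, let $x_i=\Phi^{-1}((b_i+\upsilon_i)/q)$, where the $\upsilon_i$ are independent and uniform on $(0,1)$. The $x_i$ are $2D_*$-wise independent standard Gaussians.

Let $\theta$ be as in Theorem 16. The map $\Phi^{-1}$ is $O(n/\delta)$-Lipschitz on $[\delta/(4n),1-\delta/(4n)]$. So for some $q=\mathrm{poly}(nk/\delta)$ we have $|x-\widetilde x|\le\theta$ with probability at least $1-\delta$. If $\gamma(K)\ge\delta$, then in normal form
$$\Pr[x\in K_{-\theta}]-\delta\le\Pr[\widetilde x\in K]\le\Pr[x\in K_\theta]+\delta .$$
Apply Theorem 19 to $K_{\pm\theta}$, and then Theorem 16. If $\gamma(K)<\delta$, enlarge $K$ as in the previous proof. ∎

For the cube, let $w_i$ be the projection of the $i$-th basis vector onto $(\ker A)^\perp$. The numbers $|w_i|^2$ are the *leverage scores* of $A_1,\dots,A_n$.

**Theorem 21.** *Suppose $\sum_i|w_i|^4\le c\delta/D_*^2$. Then every $2D_*$-wise uniform distribution $\mu$ on $\{-1,1\}^n$ satisfies $|\mu(K)-\gamma(K)|\le C\delta$. In particular, such spectrahedra are $O(\delta)$-fooled on the cube with seed length $O(D_*\log(2n))$.*

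*Proof.* We verify domination. Let $P$ have degree at most $D_*$ on $(\ker A)^\perp$, and write $\partial_i=\langle w_i,\nabla\rangle$. The Laplacian on this space is $\sum_i\partial_i^2$. Therefore
$$\mathbb E_\mu P\Big(\sum_ix_iw_i\Big)^2=\Big[\prod_i\cosh(\partial_i)\,P^2\Big](0)=\mathbb E_\gamma\Big[\prod_i\big(\cosh(\partial_i)e^{-\partial_i^2/2}\big)P^2\Big].$$
Put $z_i=2|w_i|\sqrt{D_*}\le1$. Leibniz's rule and Fact 1(d) give
$$|\mathbb E\,\partial_{i_1}\cdots\partial_{i_m}P^2|\le z_{i_1}\cdots z_{i_m}\|P\|^2 .$$
The entire function $\cosh(z)e^{-z^2/2}-1$ vanishes to order four at $0$. So the relative error in the second moment is at most $\prod_i(1+Cz_i^4)-1\le\delta$. Theorem 19 now applies, both to $\mu$ and to the uniform distribution. ∎

## 7 Optimality of the exponents

We move the top eigenvalue of a GOE matrix while preserving its low-order power sums.

**Lemma 22.** *Fix $\varepsilon>0$ and let $1\le D\le k^{1/3-\varepsilon}$. There is a random symmetric matrix $W'$ that has the same moments as a GOE matrix up to degree $D$, and satisfies $\lambda_{\max}(W')\ge2+1/(2D^2)$ with probability $1-o(1)$.*

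*Proof.* Let $\mathcal J=[-2-D^{-2},\,2+D^{-2}]$, and let $\|\cdot\|_{\rm sc}$ be the $L^2$ norm of the semicircle law. Its orthonormal polynomials are $U_j(2\cos\alpha)=\sin((j+1)\alpha)/\sin\alpha$. Put $\omega=\min(D,1/\sin\alpha)$.

For $j<D$ we have $|U_j|\le\omega$ and $|\partial_\alpha U_j|\le2D\omega$ on $[-2,2]$. On all of $\mathcal J$ we have $|U_j|\le CD$ and $|U_j'|\le CD^3$. So every $f$ of degree less than $D$ with $\|f\|_{\rm sc}=1$ satisfies
$$|f(2\cos\alpha)|\le\frac{\sqrt D}{\sin\alpha},\qquad\sup_{\mathcal J}|f|\le CD^{3/2},\qquad\int_{\mathcal J}|(f^2)'|\le CD^3. \tag{14}$$

Call $(\lambda_1,\dots,\lambda_k)\in\mathcal J^k$ *balanced* if its counting function is within $2k^\varepsilon$ of $kF_{\rm sc}$. We have $k^\varepsilon D^3=o(k)$. So integration by parts and (14) show that a balanced configuration satisfies
$$\sum_{i\ge2}f(\lambda_i)^2\ge\frac k2\|f\|_{\rm sc}^2\qquad(\deg f<D).$$
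Consequently there is a unique polynomial $g$ of degree less than $D$ with
$$\sum_{i\ge2}g(\lambda_i)f(\lambda_i)=-f(\lambda_1)\qquad(\deg f<D). \tag{15}$$
It depends smoothly on the configuration. Taking $f=g$ gives $\|g\|_{\rm sc}\le CD^{3/2}/k$.

Start from a GOE spectrum satisfying Fact 7, with $\lambda_1$ the largest eigenvalue. Run the flow
$$\dot\lambda_1=1,\qquad\dot\lambda_i=g(\lambda_i)\quad(i\ge2)$$
until $\lambda_1=2+1/(2D^2)$. This takes time at most $D^{-2}$.

While the configuration is balanced, (14) gives, for $i\ge2$,
$$|\dot\lambda_i|\le CD^3/k,\qquad k\,F_{\rm sc}'(\lambda_i)\,|\dot\lambda_i|\le CD^2 .$$
So each such $\lambda_i$ moves by $O(D/k)=o(D^{-2})$, and each $kF_{\rm sc}(\lambda_i)$ moves by $O(1)$. The points stay in $\mathcal J$, and the maximal error of the counting function grows by $O(1)$. The configuration therefore remains balanced, and the flow exists for the whole time.

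By (15), the power sums $\sum_i\lambda_i^j$ with $j\le D$ are constant along the flow. If the conclusion of Fact 7 fails, leave the spectrum unchanged. Let $W'$ have the final spectrum and independent Haar-distributed eigenvectors.

The Haar average of a polynomial of degree at most $D$ in the entries is a symmetric polynomial of degree at most $D$ in the eigenvalues. It is therefore determined by the first $D$ power sums. So $W'$ has the required moments. ∎

**Theorem 23.** *Result 2 holds. Both of its exponents are also necessary for bounded independence on the cube, even when $\sum_i|w_i|^4$ and $\max_i\|A_i\|_{\rm op}$ are arbitrarily small.*

*Proof.* In both cases we take $K=\{x:A(x)\preceq2+1/(4D^2)\}$.

*Arbitrary spectrahedra.* Let $D=\lfloor k^{1/3-\varepsilon}\rfloor$, and let $A$ be a linear bijection that takes $\gamma$ to the GOE. Let $\mu$ be the law of $A^{-1}(W')$. Fact 7 gives $\gamma(K)\to1$, and Lemma 22 gives $\mu(K)\to0$.

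*Positive spectrahedra.* Let $D=\lfloor k^{1/4-\varepsilon}\rfloor$. A standard Gaussian vector $a\in\mathbb R^k$ satisfies
$$\mathbb E\langle a,Ma\rangle^2=2\operatorname{Tr}M^2+(\operatorname{Tr}M)^2$$
for symmetric $M$. By Carathéodory's theorem, the same identity holds for a finitely supported distribution, with atoms $a_i$ and weights $\pi_i$. Put $A_i=\sqrt{\pi_i/k}\;a_ia_i^{\mathsf T}\succeq0$.

Comparing covariances shows that $A(x)$ has the law of $W+Z/\sqrt k$, where $W$ is a GOE matrix and $Z$ is an independent standard normal. Thus $\gamma$ is the law of $A^+(W+Z/\sqrt k)+x_\perp$. Here $A^+$ is the pseudoinverse, and $x_\perp$ is an independent standard Gaussian on $\ker A$.

Replace $W$ by $W'$ to obtain $\mu$, which matches $D$ Gaussian moments. Since $k^{-1/2}=o(D^{-2})$, we again have $\gamma(K)\to1$ and $\mu(K)\to0$.

*The cube.* Fix a large $k$ and either example. Replace each $x_i$ by $y_i=(x_{i1}+\dots+x_{iN})/\sqrt N$. As $N\to\infty$, both regularity parameters tend to zero, and the acceptance probability under uniform bits tends to $\gamma(K)$. We claim that, for all large $N$, some $D$-wise uniform distribution is accepted with probability less than $1/2$.

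Suppose this fails for infinitely many $N$. Linear programming duality and symmetrization within blocks give polynomials $P_N(y)$ of degree at most $D$. They satisfy $P_N\le1_K$ on the support of $y$, and $\mathbb EP_N\ge1/2$ under uniform bits. Their $L^1$ norms are at most $3/2$.

By the central limit theorem and equivalence of norms in finite dimension, the coefficients of $P_N$ are bounded. So a subsequence converges to a polynomial $P$. The supports become dense and $K$ is closed, so $P\le1_K$ everywhere. Also $\mathbb E_\gamma P\ge1/2$. Then $\mu(K)\ge\mathbb E_\mu P\ge1/2$, a contradiction. ∎

**Remark 24.** The positive example on the cube has $\sum_iA_i^2=(1+2/k)I$ and $\|B\|_{\rm op}\le3$. For any $\tau>0$ it is $(\tau,2)$-regular in the sense of [AY] once $N$ is large. Under uniform bits, $\lambda_{\max}(A(x))$ then lies within $k^{-1/3}$ of $2$ with probability $1-o(1)$. This contradicts the Littlewood–Offord bound stated in [AY]. Theorem 23 likewise contradicts the invariance principle stated there for $O(\log k)$-wise uniform inputs.
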